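\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lk}{{\rm lk}}
\newcommand{\HF}{\widehat{HF}}

\begin{document}

\title{Lens space surgeries on spherical braids and twist positive knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Berge conjecture for $S^1\times S^2$ predicts that a knot with an integral lens space surgery is doubly primitive. We prove it for the lens spaces $L(m^2,mk\pm1)$ with $\gcd(m,k)=1$, which are the boundaries that occur in rational blow-downs. The knots in question include hyperbolic knots of arbitrarily large volume, and each of them is the closure of an explicit positive braid. By the same method, a knot in $S^3$ whose lens space surgery has the changemaker vector of a Berge knot of type VII is that Berge knot if and only if it is twist positive.
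\end{abstract}

\maketitle

\section{Introduction}

A knot is {\it doubly primitive\/} if it lies on a genus two Heegaard surface and represents a free generator in both handlebodies. Equivalently, it has an integral surgery to a lens space in which the dual knot is $1$--bridge with respect to the Heegaard torus \cite{Ber}. The Berge conjecture asserts that every knot in $S^3$ with an integral lens space surgery is doubly primitive. Greene determined the lens spaces and the dual homology classes that can occur \cite{Gre13}. The conjecture itself is known for slopes at least $4g-1$ \cite{Bak06}, for tunnel number one \cite{LMP}, and for genus at most five \cite{SS26}.

The theory of $L$--space knots grew out of this problem, and the known knots with lens space surgeries are closures of positive braids. However, Baker and Kegel \cite{BK24} found a hyperbolic $L$--space knot that is not braid positive, and Himeno \cite{Him25} found infinitely many. So a positive braid cannot be obtained from the $L$--space condition alone. In this paper, we obtain one from the symplectic fillings of the lens space.

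Our main result concerns the same conjecture for knots in $S^1\times S^2$, proposed by Greene \cite{Gre13} and by Baker, Buck and Lecuona \cite{BBL16}. Here the knot must be a spherical braid \cite{NW14}, and the lens space must belong to one of the four families of Lisca \cite{Lis07, BBL16}. The possible dual homology classes have been studied by Cebanu \cite{Ceb12} and by Greene, Liang and Luecke \cite{GLL26}. We determine the knots themselves for the first of the four families.

Write $[i_1,\ldots,i_j]$ for the product of the standard braid generators with these indices. Define the positive $n$--braids
\[
\delta=[1,2,\ldots,n-1],\qquad \beta(n,l,i)=\delta^{\,l}\cdot[1,2,\ldots,i-1]^{\,i}.
\]

\begin{theorem}\label{thm_main}
Let $m\ge2$ and $\gcd(m,k)=1$. If a knot $K\subset S^1\times S^2$ has an integral surgery yielding $L(m^2,mk\pm1)$, then $K$ is doubly primitive. Up to homeomorphism of $S^1\times S^2$, it is the closure of a braid $\beta(m,l,i)$, and at most two knots yield a given such lens space.
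\end{theorem}

These lens spaces arise from torus knots and from knots on a genus one fiber surface \cite{Yam07, BBL16}. The latter family contains hyperbolic knots of arbitrarily large volume \cite{BBL16}.

To state the result for $S^3$, define a sequence $w(s,t)$ for coprime $s,t\ge1$ by
\[
w(1,1)=(1),\qquad w(s,t)=w(t,s)=(t,\,w(s-t,t))\quad(s>t).
\]
Its entries have sum $s+t-1$, and their squares have sum $st$. Recall that a positive integral lens space surgery has a {\it changemaker vector\/} \cite{Gre13}; the definition is recalled in Lemma \ref{lem_W}. For coprime $a>b\ge2$, the closure of $\beta(a,a+b,b)$ is Berge's knot of type VII, which lies on the fiber surface of the trefoil and has lens space slope $a^2+ab+b^2$ \cite{Ber, Yam05}.

\begin{theorem}\label{thm_S3}
Let $a>b\ge2$ be coprime, and let $K\subset S^3$ have a lens space surgery with changemaker vector $(w(a,a+b),b)$. If the braid index of $K$ is at most $a$, then $K$ is the closure of $\beta(a,a+b,b)$.
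\end{theorem}

A knot is {\it twist positive\/} if it is the closure of a positive braid containing a full twist on all of its strands \cite{KM25}.

\begin{corollary}\label{cor_twist}
A knot in $S^3$ having a lens space surgery with this changemaker vector is the closure of $\beta(a,a+b,b)$ if and only if it is twist positive.
\end{corollary}

The proofs have two steps. First, two chains of symplectic spheres in a filling of the lens space force the braid to be a rotation followed by a single Dehn twist. Second, Heegaard Floer homology identifies the twisting curve. Hedden and Plamenevskaya \cite{HP13} suggested approaching the Berge conjecture through the tight contact structures induced by the dual knot. Symplectic disks associated with fillable surgeries appear in work of Mark and Tosun \cite{MT23}, and the passage from fillings to positive factorizations is due to Wendl \cite{Wen10}, and to Min, Roy and Wang \cite{MRW} in the presence of a multisection.

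We remark that neither conjecture is proved here in full. Our argument does not apply to the other three families of Lisca, and we could not remove the hypothesis on the braid index from Theorem \ref{thm_S3}.

\section{Symplectic fillings}

In this section, we turn a filling of the lens space into a symplectic $4$--manifold in which $K$ bounds a disk. Let $Y$ be the lens space and $K^*\subset Y$ the dual knot. We treat two cases together.
\begin{itemize}
\item[(A)] $K$ is as in Theorem \ref{thm_main}, and $n=m$. After reversing orientations if necessary, $Y=L(m^2,mk+1)$ with $0<k<m$.
\item[(B)] $K$ is as in Theorem \ref{thm_S3}, and $n=a$. The surgery slope is $p=a^2+ab+b^2$.
\end{itemize}
Heegaard Floer homology is taken over $\Z/2$. A knot in an $L$--space $Y$ is {\it Floer simple\/} if its knot Floer homology has rank $|H_1(Y)|$.

\subsection{Lens spaces}
We orient $L(p,q)$ as the boundary of the linear plumbing $P(p,q)$ with weights $-a_v\le-2$ given by the continued fraction of $p/q$. The spheres of the plumbing are called {\it vertices}, and consecutive ones have intersection number $+1$. We put $\langle x,y\rangle=-x\cdot y$, and write $v^*$ for the basis dual to the vertices with respect to $\langle\,,\rangle$. For the first vertex, $\langle v^*,v^*\rangle=q/p$.

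Every orientation-preserving diffeomorphism of $L(p,q)$ extends over $P(p,q)$, preserving the chain of vertices up to reversal and an overall sign \cite{Bon83}. Every tight contact structure on $L(p,q)$ is filled by a Stein structure on $P(p,q)$, given by a chain of Legendrian unknots, and $|c_1(v)|\le a_v-2$ \cite{Gir00, Hon00}. We call a subchain {\it extremal\/} if $c_1(v)=\varepsilon(a_v-2)$ on it for a single sign $\varepsilon$. The boundary of an extremal chain carries the universally tight structure, which is that of the link of a cyclic quotient singularity.

\subsection{A planar open book}
In case (A), $K$ is a closed braid \cite{NW14}, and it has $m$ strands because $|H_1(Y)|=m^2$. The punctured spheres are the pages of a rational open book of $Y$ with binding $K^*$, in the sense of \cite{BEV12}.

In case (B), $K$ is strongly quasipositive \cite{Hed10}, and a braid of minimal index maximizes the self-linking number \cite{DP13, LM14}. After positive stabilizations, $K$ is therefore a closed $a$--braid with self-linking number $2g(K)-1$. Let $A$ be its axis. The punctured disks are the pages of a rational open book of $Y$ with binding $K^*\cup A$.

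In both cases a page meets a neighborhood of $K^*$ in $n$ longitudes of $K^*$. Let $\xi$ be the supported contact structure.

\begin{lemma}\label{lem_tight}
The contact structure $\xi$ is tight. In case {\rm (A)}, $K^*$ is Floer simple, and the contact structure supported on $-Y$ is also tight.
\end{lemma}
\begin{proof}
Case (A) is a theorem of Ni and Vafaee \cite{NV19}, which holds for any knot in an $L$--space with an $S^1\times S^2$ surgery.

In case (B), take a contact form supported by the disk open book of $S^3$ that is $T^2$--invariant near $K$. Remove $K$, continue rotating the contact planes until their slope first equals $p$, and collapse. This can be done with $d\alpha$ positive on the pages, so $\xi$ is the inadmissible transverse $p$--surgery on the braid. By \cite{Con19}, it is the positive contact surgery with negative stabilizations on a Legendrian approximation. By \cite[Theorem 1.1]{Gol15}, its contact invariant is nonzero if $sl=2\tau-1$, $p\ge2\tau$ and $\tau=\nu$. These conditions hold: we have $\tau=\nu=g(K)$, and $p-2g(K)$ is the sum of the entries of the changemaker vector \cite{Gre15}.
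\end{proof}

\subsection{Capping the binding}
Let $P$ be a strong symplectic filling of $(Y,\xi)$ that is diffeomorphic to the linear plumbing. Attach $2$--handles to $P$ along the binding with the page framing, and call the result $W$. Let $D$ be the cocore of the handle attached along $K^*$, and in case (B) let $D_A$ be the other cocore. Thus $\partial W=S^1\times S^2$, $\partial D=K$, and $H_2(P)\subset H_2(W)$ consists of the classes that have zero intersection with the cocores.

As in \cite{Eli04}, $W$ is symplectic. We recall the construction in order to see the cocores. Let $\alpha$ be a supported contact form and $\Theta$ a closed $1$--form defining the pages. On a tube $\{0\le\rho\le\epsilon\}$ around $K^*$, we may assume that
\[
\alpha=\rho\,d\theta+(1-\rho)\,dz,\qquad \Theta=n\,d\theta .
\]
Let $Y^\circ$ be the complement of the tubes around the binding, and fix $T>1$. The form $d(\alpha+t\Theta)$ is symplectic on $[0,T]\times Y^\circ$, with concave boundary at $t=0$. Near the tube it equals $dx\wedge d\theta+dy\wedge dz$, where $x=\rho+nt$ and $y=1-\rho$. Extend it by the toric piece over the polygon
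\[
\{x\ge0,\quad 1-\epsilon\le y\le2,\quad 1\le x+y\le1+nT\},
\]
collapsing the $\theta$--circles over $x=0$ and the $z$--circles over $y=2$. Do the same near $A$, with $n$ replaced by $1$, and glue the result to a rescaling of $P$. Then $\partial W$ is fibered by symplectic spheres, and the cocores, which lie over $y=2$, are symplectic disks meeting these spheres orthogonally and positively.

The monodromy of $\partial W$ is Hamiltonian, so $W$ can be capped symplectically by $S^2\times D^2$. The result $Z$ is simply connected and contains a symplectic sphere $F$ of square zero. By \cite{McD90}, $Z$ is a blown-up sphere bundle over $S^2$ with fiber $F$. Hence $H_2(W)=F^\perp$ has a basis $F,E_1,\ldots,E_N$, where the $E_i$ are disjoint exceptional spheres. The classes $F-E_i$ are also exceptional, and we may replace any $E_i$ by $F-E_i$. We have $c_1(F)=2$, $c_1(E_i)=1$ and $F\cdot D=n$. Put
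\[
\sigma_i=E_i\cdot D,\qquad \sigma=(\sigma_1,\ldots,\sigma_N).
\]

\begin{lemma}\label{lem_exc}
Let $\Gamma\subset P$ be a union, possibly empty, of symplectic spheres meeting orthogonally and positively. Let $J$ be generic among the compatible almost complex structures on $Z$ for which $\Gamma$, the cocores and the fibers of $\partial W$ are holomorphic. If an exceptional class $e\in H_2(W)$ has non-negative intersection with each sphere of $\Gamma$, then it is represented by an embedded $J$--sphere in the interior of $W$.
\end{lemma}
\begin{proof}
The class $e$ is represented by a stable $J$--curve of genus zero. Some underlying simple component $C$ satisfies $C\cdot e<0$, and hence $C^2<0$. It is not a sphere of $\Gamma$, so genericity gives $c_1(C)\ge1$. By the adjunction formula, $C$ is an exceptional sphere. Distinct exceptional classes have non-negative intersection, so $[C]=e$. Since $e\cdot F=0$, the sphere $C$ misses $\partial W$, and it cannot lie in the cap.
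\end{proof}

\begin{lemma}\label{lem_W}
We have $0\le\sigma_i\le n$. In case {\rm (B)}, we can choose the $E_i$ so that $E_i\cdot D_A=0$. Then $H_2(P)=\sigma^\perp\subset\bigoplus\Z E_i$, and $\sigma$ is the changemaker vector.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem_exc} with $\Gamma=\emptyset$ to $E_i$ and $F-E_i$, and use positivity of intersections. In case (B), $F\cdot D_A=1$, so exactly one of these two classes has zero intersection with $D_A$. Now $\bigoplus\Z E_i$ is the intersection lattice of the union of $P$ and the reversed trace of the surgery. The changemaker vector is by definition the generator of $H_2(P)^\perp$ in this lattice, written with non-negative entries.
\end{proof}

\section{Two extremal chains}

In this section, we show that deleting one vertex of $P$ leaves two extremal chains. Throughout, $\Z^N$ denotes $H_2(W)/\Z F$ with the form $\langle\,,\rangle$.

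\subsection{A model}
Consider the curve $y^s=x^t$ in $\mathbb{C}\times\mathbb{CP}^1$ and the fiber $F=\{x=0\}$. Its toric resolution is a sequence of $r$ blow-ups, with exceptional classes $E_1,\ldots,E_r$ and multiplicities $w(s,t)$. The total transform of $F$ is a chain of $r+1$ spheres, which form a basis of $\Z F\oplus\bigoplus\Z E_i$. One end of the chain is the proper transform $v_0$ of $F$. The last exceptional sphere $e=E_r$ has multiplicity $s$ in $F$. The resolved curve meets $e$ once, and misses the other spheres.

In case (A), we take $(s,t)=(m,k)$. Deleting $e$ leaves two chains $\Gamma_1\ni v_0$ and $\Gamma_2$. Read from $e$, they have continued fractions $m/h$ and $m/(m-h)$ for some $h$ prime to $m$. Put $u=E_r-E_{r+1}$.

In case (B), we take $(s,t)=(a,a+b)$, so that $w(s,t)=(a,b,\ldots)$ and $v_0=F-E_1$. Deleting $v_0$ and $e$ leaves two chains $\Gamma_1$ and $\Gamma_2$, of determinants $a+b$ and $a$. Their outer ends are the first and second exceptional spheres. Each chain has a weight at most $-3$, because $a>b\ge2$. Put $u=E_2-E_{r+1}$.

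In both cases $\Gamma_1,u,\pm\Gamma_2$ is a chain, and $u$ is its only vertex involving $E_{r+1}$.

\subsection{The lattice of $W$}

\begin{lemma}\label{lem_latticeB}
In case {\rm (B)}, after reordering the $E_i$, the vertices of $P$ are $\Gamma_1,u,-\Gamma_2$ up to an overall sign.
\end{lemma}
\begin{proof}
These classes form a basis of $\Lambda=\sigma^\perp$, where $\sigma=(w(a,a+b),b)$. A linear lattice determines its weights up to reversal \cite[Proposition 3.6]{Gre13}. So this basis differs from the vertex basis by an automorphism $g$ of $\Lambda$.

The correction terms of $Y$ are computed from $\Lambda$ \cite{OS03B}, and they determine the Turaev torsion of $Y$ \cite{Rus04}. Hence $g$ preserves the torsion. Let $C_1,C_2\in\Lambda^*/\Lambda=H_1(Y)$ be the classes of the two Heegaard cores. At a nontrivial character $\chi$, the torsion is $(\chi(C_1)-1)^{-1}(\chi(C_2)-1)^{-1}$ up to a root of unity. By Franz's independence lemma \cite{Mil66}, $g$ permutes $\pm C_1,\pm C_2$. If $g(C_1)=\pm C_2$, then $C_1$ and $C_2$ have the same self-linking, so the chain is palindromic, and we compose $g$ with its reversal.

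Thus we may assume that $g$ acts on $\Lambda^*/\Lambda$ by $\pm1$. Then $g$ extends to an isometry of $\Z^N$ taking $\sigma$ to $\pm\sigma$. Such an isometry is a permutation up to an overall sign.
\end{proof}

In case (A), we also carry out the construction of Section 2 for $-Y$, keeping the orientation of the pages. We denote the resulting objects by $W'$, $D'$, $E'_j$ and $\sigma'$. Put $w=w(m,k)$, and let $w'$ be $w(m,m-k)$ with its last entry $1$ deleted.

\begin{lemma}\label{lem_latticeA}
In case {\rm (A)}, the $E_i$ and $E'_j$ can be chosen so that the following hold.
\begin{enumerate}
\item The vertices of $P$ are $\Gamma_1,u,\Gamma_2$ modulo $F$.
\item The class of $x\in H_2(W)$ in $H_2(P)^*/H_2(P)=H_1(Y)$ is $(x\cdot D)[K^*]$, for a suitable orientation of $K^*$.
\item There is a unit $t$ modulo $m$, which determines $[K^*]$ up to sign, such that $\sigma\equiv t\,(w,1)$ and $\sigma'\equiv\pm t\,w'$ modulo $m$.
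\end{enumerate}
\end{lemma}
\begin{proof}
Modulo $F$, the chain $\Gamma_1,u,\Gamma_2$ is a basis of
\[
\Lambda=\{x\in\Z^{r+1}\mid\langle x,(w,1)\rangle\equiv0\bmod m\}.
\]
The vector $(w,1)$ pairs to $-m$ with $v_0$ and to zero with the other vertices. Therefore $v_0^*=-(w,1)/m$, which has norm $(mk+1)/m^2$. Since $\Lambda$ has determinant $m^2$, this is the chain of $P(m^2,mk+1)$.

The group $\Lambda^*/\Lambda$ is cyclic of order $m^2$, so $\Lambda$ has only one overlattice of index $m$ in $\Lambda^*$. Both $\Z^{r+1}$ and $H_2(W)/\Z F$ are such overlattices. This proves (1).

Removing a neighborhood of $D$ from a surface representing $x$ leaves a surface in $P$ bounded by $x\cdot D$ parallel copies of $K^*$. This proves (2).

Let $C$ be the Heegaard core that is a meridian of the first vertex. Taking the linking number with $C$ in (2) gives
\[
\sigma_i\,\lk(K^*,C)\equiv\pm\langle E_i,v_0^*\rangle \pmod 1,
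\]
with a sign independent of $i$. Since $K^*$ has order $m$, we obtain $\sigma\equiv t\,(w,1)$, where $t^{-1}=\pm m\,\lk(K^*,C)$.

For $-Y$, start from the model with $(s,t)=(m,m-k)$. Delete $e$, and replace its two neighbors by their difference, which does not involve $E_r$. After changing signs on one side, we obtain a chain that is a basis of
\[
\{x\in\Z^{r-1}\mid\langle x,w'\rangle\equiv0\bmod m\}.
\]
Its first dual vector is $\pm w'/m$, of norm $(m^2-mk-1)/m^2$. So it is the chain of the plumbing bounded by $-Y$, and $C$ is again a meridian of the first vertex. The same argument now gives $\sigma'\equiv\pm t\,w'$.
\end{proof}

\subsection{Rotation numbers}

\begin{lemma}\label{lem_extremal}
Let $P$ be the Stein filling given by a chain of Legendrian unknots. Then $\Gamma_1$ and $\Gamma_2$ are extremal. In case {\rm (A)}, there are at most two possibilities for $\pm[K^*]$.
\end{lemma}
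\begin{proof}
In case (B), this follows from Lemma \ref{lem_latticeB}, since $c_1(E_i)=1$ and the spheres of the model satisfy the adjunction formula. We consider case (A).

\begin{claim}\label{claim_sum}
$\sum_i\sigma_i(m-\sigma_i)+\sum_j\sigma'_j(m-\sigma'_j)=2m(m-1)$.
\end{claim}
\begin{proof}
Glue $W$ to $W'$ along the boundary so that $D\cup D'$ is a sphere $R$. Both disks induce the surgery framing on $K$, so $R^2=0$. Along the boundary, both almost complex structures may be taken to split as the tangent bundle of the fibers plus a trivial line bundle tangent to the disks. Hence they glue, and $c_1(R)=2$.

In the rest of this proof, let $i$ run over the exceptional classes of both $W$ and $W'$, and let $N_0$ be their number. The closed manifold has Euler characteristic $4+N_0$ and signature $-N_0$, so $c_1^2=8-N_0$. The orthogonal complement of the $E_i$ is rationally spanned by $F$ and $R_0=R+\sum\sigma_iE_i$, where
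\[
F\cdot R_0=m,\qquad R_0^2=\sum\sigma_i^2,\qquad c_1(R_0)=2+\sum\sigma_i .
\]
The projection of $c_1$ to this complement has square $8$. Since $c_1(F)=2$ and $F^2=0$, this says that
\[
8=\frac4m\Bigl(2+\sum\sigma_i\Bigr)-\frac4{m^2}\sum\sigma_i^2,
\]
which is the claim.
\end{proof}

Put $S=\sum_{i=1}^r\sigma_i(m-\sigma_i)$. The sequences $w(m,k)$ and $w(m,m-k)$ differ only in their first entries, which are opposite modulo $m$. By Lemmas \ref{lem_W} and \ref{lem_latticeA}, the two sums in Claim \ref{claim_sum} are therefore $S+\sigma_N(m-\sigma_N)$ and $S-\sigma_N(m-\sigma_N)$. Hence
\begin{equation}\label{eq_S}
S=m(m-1)=\sum_{i=1}^r w_i(m-w_i).
\end{equation}

A vertex $v$ of $\Gamma_1\cup\Gamma_2$ has the form $\sum_{i\le r}x_iE_i+jF$, with $v\cdot D=0$. Thus
\[
c_1(v)=\langle x,\kappa\rangle,\qquad\text{where }\ \kappa=(1-2\sigma_i/m)_{i=1}^r .
\]
These vertices span $\Q^r$, and $\langle\kappa,\kappa\rangle=r-4S/m^2$. The same computation in the model, with $w_i$ in place of $\sigma_i$, gives the vector $\kappa_0$ that takes the value $2-a_v$ on each vertex. By \eqref{eq_S}, $\kappa$ and $\kappa_0$ have the same norm.

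The numbers $\langle v^*,v'^*\rangle$, computed in one chain $\Gamma_j$, are all positive, and $|c_1(v)|\le a_v-2$. So equality of the norms forces both chains to be extremal. Finally, the two signs determine $\kappa$, and hence $t\equiv\sigma_r$. Changing both signs replaces $t$ by $-t$.
\end{proof}

\begin{proposition}\label{prop_chains}
The filling $P$ can be chosen so that $\Gamma_1$ and $\Gamma_2$, suitably oriented, are disjoint chains of symplectic spheres. Moreover, there is an exceptional class $e$ with $e\cdot D=1$ such that
\[
\Gamma_1,\,e,\,\Gamma_2\quad\text{in case {\rm (A)}},\qquad F-E_1,\,\Gamma_1,\,e,\,\Gamma_2\quad\text{in case {\rm (B)}}
\]
is a chain that blows down to a sphere of square zero. The corresponding total transform has class $F$, and contains $e$ with multiplicity $n$.
\end{proposition}
\begin{proof}
Deleting the unknot $u$ splits the Legendrian chain. So the Stein filling contains disjoint Stein subdomains $P_1$ and $P_2$, given by $\Gamma_1$ and $\Gamma_2$. By Lemma \ref{lem_extremal}, their boundaries are universally tight. Replace each $P_j$ by a small convex neighborhood of the exceptional divisor in the minimal resolution of the corresponding singularity. The gluing maps extend over the plumbings, so the diffeomorphism type and the vertices of $P$ are unchanged. We form $W$ from this new filling; Lemmas \ref{lem_latticeB} and \ref{lem_latticeA} still apply.

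In case (B), each chain has a weight at most $-3$. So the adjunction formula shows that its symplectic orientation is that of the model, and we take $e=E_r$.

In case (A), orient both chains symplectically. Let $x_j$ and $y_j$ be the dual vectors, computed in $\Gamma_j$, of the end next to $u$ and of the other end. The lattice $\Z^r$ contains $x_1+x_2$ or $x_1-x_2$, namely $\pm E_r$. Modulo the span of $\Gamma_1\cup\Gamma_2$, we have $x_1\equiv hy_1$ and $x_2\equiv-hy_2$. Hence $\Z^r$ contains $x_1+x_2$ or $y_1+y_2$.

The two chains have complementary continued fractions, from whichever end they are read. So the vector just found has norm one, and its negative lifts to an exceptional class $e$. This class meets one end of each chain once, and $\Gamma_1,e,\Gamma_2$ blows down to a sphere of square zero, with $e$ of multiplicity $m$. The total transform lies in $F^\perp$, has square zero, and has $c_1=2$. So it equals $F$, and $F\cdot D=m$ gives $e\cdot D=1$.
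\end{proof}

\section{The monodromy}

In this section, we read off the braid from a fibration of $W$. We use the filling of Proposition \ref{prop_chains}, and write $P_j$ for a regular neighborhood of $\Gamma_j$.

\begin{proposition}\label{prop_monodromy}
The braid of $K$ is conjugate to $\delta^lT_c$, where $l$ is prime to $n$ and $T_c$ is the positive Dehn twist along a simple closed curve $c$ on the page. The curve $c$ encloses $\sigma_N$ punctures, on the side away from $A$ in case {\rm (B)}.

Let $K'$ be the closure of $\delta^l$, and let $Y'$ be the surgery on $K'$ along the slope of the Seifert fibers. Then $Y'=\partial P_1\#\partial P_2$, and $P$ is obtained from $P_1\natural P_2$ by attaching a $2$--handle along $c\subset Y'$. In case {\rm (B)}, $l=a+b$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem_exc} with $\Gamma=\Gamma_1\cup\Gamma_2$ to the classes $e$, $E_N$ and $F-E_N$, and also to $F-E_1$ in case (B). We obtain two disjoint reducible curves of class $F$. One is the chain $\Phi_1$ of Proposition \ref{prop_chains}, and the other is $\Phi_2=E_N\cup(F-E_N)$. The disk $D$ meets $\Phi_1$ only once, transversely, at a point of $e$. In case (B), $D_A$ meets each $\Phi_j$ once, in $F-E_1$ and in $F-E_N$ respectively.

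After a small isotopy of symplectic surfaces, all intersections are positive orthogonal double points \cite{Gom95}. A neighborhood of $\Phi_j$ is then symplectomorphic to a neighborhood of a singular fiber in a toric ruled surface. By further local isotopies, the cocores are holomorphic in these neighborhoods. Near $\Phi_1$, we can also make them invariant under the circle action that fixes $e$. Choose a new compatible $J$ that is the toric complex structure near $\Phi_1\cup\Phi_2$, and for which the cocores and the fibers of $\partial W$ are holomorphic.

A $J$--curve of class $F$ passes through every point of $Z$. If it is different from $\Phi_1$ and $\Phi_2$, then it is disjoint from them. The components of $\Phi_1\cup\Phi_2$ span $F^\perp$, and $F$ is primitive. So such a curve is irreducible, and it is embedded by the adjunction formula. As in \cite{McD90, Wen18}, these curves are the fibers of a map $\pi$ from $W$ to a disk. It is a submersion away from $\Phi_1\cup\Phi_2$, and it agrees with the toric fibration near them.

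By positivity of intersections, $\pi|_D$ is a branched covering of degree $n$ between disks. It is totally ramified at $D\cap e$, because $e$ has multiplicity $n$. By the Riemann--Hurwitz formula, it has no other branch point. Similarly, $D_A$ is a section.

Therefore the braid $\partial D$ is the product of the monodromies around the two singular fibers. Around $\Phi_2$, it is the Dehn twist along the vanishing cycle $c$, which separates the points of $D\cap E_N$ from the other points of the cocores. Around $\Phi_1$, it is given by the circle action, which has weight $n$ on the base. So it is a rotation of order $n$ that permutes the points of $D$ cyclically, and that fixes the point of $D_A$ in case (B). Such a braid is conjugate to a power $\delta^l$.

Let $W_1$ be the preimage of a small disk around $\pi(\Phi_1)$. Then $W$ is obtained from $W_1$ by attaching a $2$--handle along $c$, away from the cocores. The manifold $W_1$ is the plumbing on $\Phi_1$. Removing the cocores deletes its handle $e$, and also its handle $F-E_1$ in case (B). What remains is $P_1\natural P_2$. Its boundary is a surgery on $K'$ that is not prime, so the slope is that of the Seifert fibers.

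In case (B), this slope is $al$, and the twist along $c$ increases it by $b^2$. Hence $al+b^2=a^2+ab+b^2$, and $l=a+b$.
\end{proof}

\section{The twisting curve}

In this section, we identify $c$ and prove the theorems. Let $M$ be the exterior of $c$ in $Y'$, and let $c^*\subset Y$ be the dual knot.

We compare $c$ with the attaching circle $c_0\subset Y'$ of the standard handle $u$. This is a connected sum of Heegaard cores of $\partial P_1$ and $\partial P_2$. Its exterior $M_0$ is Seifert fibered over a disk with two cone points, of orders $(m,m)$ in case (A) and $(a+b,a)$ in case (B). The cocores of both handles have zero intersection with $\Gamma_1\cup\Gamma_2$, and meet $u$ once algebraically. Hence
\begin{equation}\label{eq_class}
[c^*]=\pm[c_0^*]=\pm[u^*]\in H_1(Y).
\end{equation}
This class is nonzero, so $M$ is irreducible.

\subsection{Floer simplicity}

\begin{lemma}\label{lem_simple}
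The knots $c^*$ and $c_0^*$ are Floer simple.
\end{lemma}
\begin{proof}
We give the proof for $c^*$; it applies to $c_0^*$ as well. Let $X$ be the $2$--handle cobordism from $Y'$ to $Y$, and let $X_0$ be the one given by $c_0$. Put $\Lambda=H_2(P)$ and $U=H_2(P_1\natural P_2)$. For both cobordisms, the $\mathrm{Spin}^c$ structures on the cobordism, on $Y'$ and on $Y$ are
\[
\mathrm{Char}(\Lambda)/2U,\qquad \mathrm{Char}(U)/2U,\qquad \mathrm{Char}(\Lambda)/2\Lambda,
\]
where $\mathrm{Char}$ denotes the set of characteristic covectors. The squares of the Chern classes are determined by the pair $U\subset\Lambda$. So are the correction terms of $Y'$ and $Y$ \cite{OS03B}.

Since $X$ is negative definite, each $\mathrm{Spin}^c$ structure $\mathfrak s$ induces an isomorphism on $HF^\infty$ \cite{OS03A}. Both ends are $L$--spaces. So $\mathfrak s$ induces a nonzero map on $\HF$ exactly when $(c_1(\mathfrak s)^2+1)/4$ equals the difference of the correction terms. Hence $X$ and $X_0$ induce the same map in each $\mathrm{Spin}^c$ structure.

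Let $Y_0$ be the surgery on $c$ whose framing is larger by one than that of $X$. There is an exact triangle
\[
\cdots\to\HF(Y')\to\HF(Y)\to\HF(Y_0)\to\cdots,
\]
whose first map is induced by $X$. For $c_0$, the third manifold is obtained by changing the weight of $u$ to $-1$.

In case (B), that manifold is a lens space of order $p-a(a+b)=b^2$. Hence $\HF(Y_0)$ has rank $b^2=|H_1(Y_0)|$, and $Y_0$ is an $L$--space.

In case (A), that manifold is $S^1\times S^2$, and the slope of $Y_0$ is the rational longitude of $M$. We use the exact triangle with Novikov coefficients, twisted by a curve that is nonzero in $H_1(M;\Q)$ \cite{AP10}. Up to rescaling the generators, the twisting multiplies the term of $\mathfrak s$ by a power of the variable. The exponent is a fixed nonzero multiple of the value of $c_1(\mathfrak s)$ on a generator of $H_2(X)$. The twisted group of $S^1\times S^2$ vanishes, so the twisted map of $X_0$ is an isomorphism. Therefore the same holds for $X$, and the twisted group of $Y_0$ vanishes. Let $Y''$ be the filling of $M$ other than $Y'$ whose slope has distance one from the slopes of both $Y$ and $Y_0$. The twisted triangle for $Y$, $Y''$ and $Y_0$ shows that $\HF(Y'')$ has rank $m^2=|H_1(Y'')|$. So $Y''$ is an $L$--space.

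In each case, the slope of $Y$ lies strictly between two $L$--space slopes, in the interval that avoids the rational longitude. By \cite{RR17}, this interval consists of $L$--space slopes, and the dual knot of an interior $L$--space slope is Floer simple.
\end{proof}

\subsection{The reducing sphere}
We use the following theorem of Matignon and Sayari.

\begin{theorem}[\cite{MS03}]\label{thm_MS}
Let $M$ be an irreducible $3$--manifold whose boundary is an incompressible torus, and let a slope $\lambda$ bound an incompressible orientable surface of genus $g$ with one boundary component. If the filling along a slope $\mu$ is reducible and $\Delta(\mu,\lambda)>2g-1$, then it contains an essential sphere that meets the core of the filling twice.
\end{theorem}

\begin{lemma}\label{lem_sphere}
The manifold $Y'$ contains an essential sphere that meets $c$ twice. In case {\rm (A)}, $M$ is Seifert fibered over a disk with two cone points.
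\end{lemma}
\begin{proof}
By \cite{NW14}, homologous Floer simple knots in an $L$--space have the same rational genus. If their exteriors are irreducible, then one is fibered exactly when the other is. By \eqref{eq_class} and Lemma \ref{lem_simple}, this applies to $c^*$ and $c_0^*$.

In case (B), $H_1(M)=H_1(M_0)=\Z$, and the fiber surface of $M_0$ satisfies $2g-1=a(a+b)-a-(a+b)$. So the longitude of $M$ bounds an incompressible surface of the same genus. Its distance from the slope of $Y'$ is $|H_1(Y')|=a(a+b)$. Since $M$ has a filling that is not prime, it is not a solid torus, and Theorem \ref{thm_MS} applies.

In case (A), the fiber of $M_0$ is a sphere with $m$ holes. So $M$ is fibered, and its fiber has the same Euler characteristic and the same number of boundary components. Thus $c^*$ is dual to a spherical $m$--braid that has an integral surgery yielding $Y$. We apply Proposition \ref{prop_monodromy} to this new braid. Since $u^*=\pm E_N$, Lemma \ref{lem_latticeA}(2) and \eqref{eq_class} show that $\sigma_N\equiv\pm1\pmod m$ for the new braid. Hence its twisting curve bounds a once-punctured disk, and its monodromy is a rotation. So $M$ is Seifert fibered over a disk with two cone points. The filling $Y'$ is along the fibers, and the vertical annulus separating the cone points gives the required sphere.
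\end{proof}

\subsection{The position of $c$ on the page}
Represent $\delta^l$ by a rotation, and let $\gamma$ be the invariant circle through the $n$ punctures. It cuts the page into two disks in case (A), and into a disk and an annulus in case (B).

\begin{lemma}\label{lem_round}
The curve $c$ is isotopic on the page to a curve that meets $\gamma$ twice.
\end{lemma}
\begin{proof}
The circle $\gamma$ sweeps out a torus containing $K'$. This torus bounds two solid tori $V_1$ and $V_2$, where $V_2$ contains $A$ in case (B). The complement of $K'$ in the torus is an annulus $Q$, which caps off to the reducing sphere of $Y'$. Hence
\[
\pi_1(Y')=G_1*G_2,\qquad G_j=\pi_1(V_j)/\pi_1(Q).
\]
The groups $G_j$ are cyclic, of orders $(m,m)$ in case (A) and $(a,a+b)$ in case (B). An arc on $\partial V_j$ with ends in $Q$ that crosses $K'$ once represents a generator of $G_j$.

Put $c$ in minimal position with respect to $\gamma$. It meets $\gamma$, because $0<\sigma_N<n$. Each arc of $c\setminus\gamma$ is embedded, so it is parallel to an arc of $\gamma$ containing some number $i$ of punctures. By minimality, $1\le i\le n-1$ for an arc in a disk, and $1\le i\le a$ for an arc in the annulus. The arc represents the $\pm i$--th power of the generator of $G_j$. This element is nontrivial in all cases, since $a<a+b$. Therefore the cyclically reduced length of $c$ in $G_1*G_2$ is $|c\cap\gamma|$.

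The essential sphere in a connected sum of two lens spaces is unique up to isotopy. By Lemma \ref{lem_sphere}, the length is at most two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
By Lemma \ref{lem_round}, $c$ encloses consecutive punctures. So Proposition \ref{prop_monodromy} shows that $K$ is the closure of $\beta(m,l,\sigma_N)$, where we may take $l>0$.

We keep the notation of the proof of Lemma \ref{lem_round}. The sphere obtained by capping $Q$ meets each of $K^*$ and $c$ twice. Its intersection with $M$ is an essential annulus whose boundary has the slope of the fibers. By Lemma \ref{lem_sphere}, this annulus cuts $M$ into two solid tori. The fiber is a longitude of $c^*$, so adding a neighborhood of $c^*$ to one of them gives a genus one Heegaard splitting of $Y$.

The knot $K^*$ meets each solid torus of this splitting in one arc. The exterior of that arc is homeomorphic to the exterior of $c\cap V_j$ in $V_j$. Since $c\cap V_j$ lies in a meridian disk, this exterior is a handlebody of genus two. An arc in a solid torus whose exterior is a handlebody is boundary parallel \cite{Gor87}. Hence $K^*$ is $1$--bridge, and $K$ is doubly primitive.

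Finally, a Floer simple $1$--bridge knot in a lens space is determined by its homology class \cite{Hed11}. By Lemma \ref{lem_extremal}, there are at most two possibilities for $K^*$, and hence for $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_S3}]
By Proposition \ref{prop_monodromy}, the braid is conjugate to $\delta^{a+b}T_c$, where $c$ encloses $b$ punctures. By Lemma \ref{lem_round}, $c$ is the standard curve around $b$ consecutive punctures. Conjugating by a power of $\delta$ gives $\beta(a,a+b,b)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_twist}]
The braid $\beta(a,a+b,b)$ contains a full twist. Conversely, let $K$ be twist positive on $n'$ strands, and put $g=g(K)$. By \cite{KM25}, $\Delta_K=t^g-t^{g-1}+t^{g-n'}+\cdots$. So the torsion coefficients of $K$ satisfy $t_i=1$ for $\max\{0,g-n'\}\le i<g$.

By \cite{Gre15}, we have $2g=p-\sum\sigma_j$, and for $0\le i\le p/2$,
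\[
8t_i=\min\{\langle x,x\rangle-N\mid x\in(2\Z+1)^N,\ \langle x,\sigma\rangle\equiv2i-p\bmod 2p\}.
\]
Since $2g=\sum\sigma_j(\sigma_j-1)\ge a(a-1)+4>2a$, we may take $i=g-a-1$. Every vector $x$ in the minimum then satisfies $|\langle x,\sigma\rangle|\ge\sum\sigma_j+2a+2$. The largest entry of $\sigma$ is $a$, so $\langle x,x\rangle>N+8$ and $t_i\ge2$. Hence $n'\le a$, and Theorem \ref{thm_S3} applies.
\end{proof}

\end{document}
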